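\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,algorithm,algpseudocode}
\usepackage[colorlinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\E}{\mathop{\mathbf E}}
\renewcommand{\Pr}{\mathop{\mathbf{Pr}}}
\newcommand{\1}{\mathbf 1}
\newcommand{\tO}{\widetilde O}
\newcommand{\eps}{\epsilon}
\newcommand{\opt}{\mathrm{opt}}

\title{Learning DNF Formulas in Time $2^{n^{0.21}}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the problem of learning a DNF formula on $n$ variables from random examples drawn from an arbitrary distribution. For formulas of polynomial size, the best known running time has been $2^{\tO(n^{1/3})}$ since the work of Klivans and Servedio in 2001. That bound is optimal for learners that fit a halfspace over a fixed set of features.

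We give an algorithm with running time $2^{O(n^{\beta})}$ for every constant $\beta>(\sqrt2-1)/2\approx0.2071$. The same bound holds for agnostically learning conjunctions, where the best known exponent was also $1/3$. From unlabeled examples, the algorithm builds a linear space of functions that approximates every conjunction in $L_1$. The construction rests on a structural statement: if a conjunction holds with noticeable probability although many of its literals fail on average, then the failing literals form clusters with short descriptions. We search through the large clusters with polynomials obtained from quantum query algorithms. What remains is handled by a recursive form of inclusion--exclusion that tolerates arbitrary correlations.
\end{abstract}

\section{Introduction}

A DNF formula is an OR of terms, each of which is a conjunction of Boolean literals. Whether such formulas can be learned efficiently is a question that goes back to the paper in which Valiant defined PAC learning \cite{Val84}. A closely related question concerns a single conjunction in the presence of arbitrary label noise, and is one of the original problems of agnostic learning \cite{KSS94}. We study both without any assumption on the distribution of the examples.

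\begin{definition}[Distribution-Free Learning]
Let $\mathcal C$ be a class of Boolean functions on $\{0,1\}^n$. A learner receives independent examples $(z,b)$ from an unknown distribution on $\{0,1\}^n\times\{0,1\}$. With probability at least $0.99$ it must output a hypothesis $h$ with $\Pr[h(z)\ne b]\le\opt+\eps$, where $\opt=\min_{f\in\mathcal C}\Pr[f(z)\neq b]$. This is \emph{agnostic learning}, and the case $\opt=0$ is \emph{PAC learning}. A time bound applies both to producing $h$ and to evaluating it.
\end{definition}

\noindent\textbf{Prior Work}
Bshouty \cite{Bsh96} and Tarui and Tsukiji \cite{TT99} learned polynomial-size DNF formulas in time $2^{\tO(\sqrt n)}$. Klivans and Servedio \cite{KS04} improved this to $2^{\tO(n^{1/3})}$ by writing every such formula as the sign of a polynomial of degree $\tO(n^{1/3})$. For agnostic learning of conjunctions, polynomial regression takes time $2^{\tO(\sqrt n)}$ \cite{KKMS08}. Diakonikolas, Kane and Ren \cite{DKR25} and Chen, Patel and Servedio \cite{CPS26} recently brought this down to $2^{\tO(n^{1/3})}$.

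\smallskip
\noindent\textbf{The Exponent $1/3$}
Razborov and Sherstov \cite{RS10} proved that any fixed set of features over which all polynomial-size DNF formulas are halfspaces has size $2^{\Omega(n^{1/3})}$. A faster linear method must therefore adapt its features to the distribution. The algorithms of \cite{DKR25,CPS26} do adapt to it, yet they arrive at the same exponent. This raises the following question.
\begin{center}
\emph{Can DNF formulas be learned under every distribution in time $2^{n^{\beta}}$ for a constant $\beta<1/3$?}
\end{center}
We show that they can.

\subsection{Main Result}

\begin{theorem}[Learning DNF Formulas and Conjunctions]\label{thm:main}
Fix a constant $\beta>(\sqrt2-1)/2$ and let $\eps\in(0,1/2)$.
\begin{enumerate}
\item DNF formulas with $M$ terms over $\{0,1\}^n$ are PAC learnable to error $\eps$ with sample size and time $\exp\big(O(n^{\beta}\log^{O(1)}(M/\eps))\big)$.
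\item Conjunctions over $\{0,1\}^n$ are agnostically learnable to error $\opt+\eps$ with sample size and time $\exp\big(O(n^{\beta}\log^{O(1)}(1/\eps))\big)$.
\end{enumerate}
\end{theorem}

In particular, the time is $2^{O(n^{0.21})}$ whenever $M$ and $1/\eps$ are at most $2^{n^{o(1)}}$. The learner uses only random examples, and its hypothesis is not a DNF formula. We do not know whether the exponent is optimal.

\subsection{Brief Overview of Techniques}

Identify an example with the set $X$ of literals that it falsifies, and a conjunction with its set $w$ of literals. The conjunction is true exactly when $X\cap w=\emptyset$. We look for a space of functions of dimension about $2^m$ that approximates this indicator in $L_1$ for all $w$ at once.

If $|X\cap w|\le R$ always, a polynomial in $|X\cap w|$ of degree about $\sqrt R$ suffices. It is not enough for this bound to hold with high probability, because the polynomial is huge outside $[0,R]$. There are thus two obstacles: the tail of $|X\cap w|$, and its mean.

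The tail is heavy when a few elements of $X$ predict many others. We partition the examples into about $2^m$ cells so that, in each cell, a short tuple $T\subseteq X$ makes only a small set $N(T)$ of elements more likely. We then expand by inclusion--exclusion, but after picking $T$ we do not expand over $N(T)$. The series converges as fast as it would for independent elements, and each term contains a smaller disjointness problem. Recursion solves instances with $|X|\le s$ in dimension about $\exp(s^{\sqrt2-1})$, and does better when the mean is small.

Now suppose that the mean is large but $X\cap w$ is empty with noticeable probability. We show that $w$ then has a large overlap with a set that has a short name and can be computed from the distribution alone. In the main case this set is a \emph{cluster}, a set of elements that all become more likely given some short tuple. Depending on the size and density of the clusters, we cover either $X$ or $w$ by them and run Grover search through the cover. The quantum algorithm serves only to show that a low-degree polynomial exists. Such polynomials take values in $[0,1]$, so they cause no trouble with tails. After these searches, what remains has $|X|\lesssim n/m^2$ and $\E|X\cap w|\lesssim n/m^4$. Inclusion--exclusion handles this remainder when $n<m^{2+2\sqrt2}$.

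\subsection{Related Work}

\paragraph{Learning DNF Formulas}
Under the uniform distribution, DNF formulas are learnable in quasi-polynomial time \cite{Ver90}, and in polynomial time with membership queries \cite{Jac97}. See \cite{CGMV26} for other structured distributions. Polynomial-time distribution-free learning is impossible under an assumption on refuting random formulas \cite{DS16}. Patel \cite{Pat26} and Barzilai \cite{Bar26} build on \cite{DKR25} to separate distribution-free learning from learning with fixed features for particular concept classes.

\paragraph{Disjointness under Product Distributions}
When the two sets are independent, disjointness has communication complexity $\widetilde\Theta(\sqrt n)$ \cite{BFS86,HMST26}. Bottesch, Gavinsky and Klauck \cite{BGK15} state the bound $\widetilde\Theta(n^{1/4})$ for quantum communication at constant error. Our intermediate Proposition~\ref{prop:bounded} has the same exponent. We prove it from scratch, since we need polylogarithmic dependence on the error and a construction that uses no distribution on $w$.

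\paragraph{Sources of Our Tools}
Lemma~\ref{lem:pin} is a variant of the pinning lemma \cite{Mon08,RT12}. Multiplying a polynomial by a function that suppresses its bad inputs is an idea of Braverman \cite{Bra10}. The pairs $(T,N(T))$ play the role of fingerprints and containers \cite{BMS15,ST15}. The use of a high central moment to find structure behind a lower deviation resembles the argument of \cite{KLM24}. Lemma~\ref{lem:search} is a simple form of variable-time search \cite{Amb10}.

\section{The Learning Algorithm and Proof Roadmap}\label{sec:roadmap}

A \emph{random set} is a map $X$ from an explicitly given finite probability space $\Omega$ to subsets of a universe $[u]$. For $w\subseteq[u]$ we write $Z(w)=\1\{X\cap w=\emptyset\}$, which is a function on $\Omega$.

\begin{definition}[Cost of Approximation]
A family of functions $f_w$ on $\Omega$ is \emph{approximated at cost $c$ with error $\delta$} if the following holds. In time $2^{O(c)}$ times a polynomial in the input size, and without knowing $w$, we can compute at most $2^c$ functions on $\Omega$ whose span contains, for every $w$, some $F_w$ with $\E|F_w-f_w|\le\delta$. The approximation is \emph{bounded} if every $F_w$ takes values in $[0,1]$.
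\end{definition}

\begin{theorem}[Features for Disjointness]\label{thm:features}
Fix $\beta>(\sqrt2-1)/2$ and let $L\ge\log n$. For every random subset of $[n]$, the functions $Z(w)$ are approximated at cost $n^\beta L^{O(1)}$ with error $2^{-L}$.
\end{theorem}

The learner applies this theorem to its own sample together with the point to be classified.

\begin{algorithm}[h]
\caption{Predicting the label of a point $z$}\label{alg:learn}
\begin{algorithmic}[1]
\State \textbf{Stored data:} $S$ labeled examples and $S-1$ unlabeled examples.
\State Let $\Omega$ be the empirical distribution of these points and $z$. Let $X$ be the set of falsified literals.
\State Compute the space $V$ of Theorem~\ref{thm:features}.
\State By linear programming, find $F\in V$ of least total loss on the labeled examples. The loss is $(1-F)_+$ for label $1$ and $F_+$ for label $0$.
\State Choose $\tau\in(0,1]$ minimizing the training error of $\1\{F\ge\tau\}$. \textbf{Return} $\1\{F(z)\ge\tau\}$.
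\end{algorithmic}
\end{algorithm}

We describe $V$ through a communication protocol between Alice, who holds $X$, and Bob, who holds $w$. The learner never runs Bob. It enumerates all the messages that he could send. Let $u=m^\kappa$, where $m$ is the target cost. The protocol has two components.

\begin{lemma}[One Round (Informal; see Lemma~\ref{lem:round})]
Let $4\le\kappa\le34/7$. With about $m$ bits, the players split the instance into three portions. The first has a bounded approximation of cost about $m$. The second is \emph{set aside}; in it, Alice's set has size at most $u/m^2$ and the expected intersection is at most about $u/m^4$. The third is \emph{postponed} and contains on average at most half of $X$.
\end{lemma}

\begin{lemma}[Small Mean (Informal; see Section~\ref{sec:small})]
If $|X|\le s$ and $\E|X\cap w|\le\mu$, then $Z(w)$ is approximated at cost about $m+\sqrt\mu+\mu^{(1-\alpha)/2}(s/m)^\alpha$, where $\alpha=\sqrt2-1$.
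\end{lemma}

The players repeat rounds until nothing is postponed, and then treat everything that was set aside as a single instance. We run this argument twice. With $\kappa=4$, the set-aside instance is small enough for Grover search, which gives the following intermediate result. With $\kappa$ close to $2+2\sqrt2$, the rounds use that result inside clusters.

\begin{proposition}[Bounded Approximation]\label{prop:bounded}
Let $u\le n$ and $L\ge\log n$. For every random subset of $[u]$, the functions $Z(w)$ have a bounded approximation of cost $u^{1/4}n^{o(1)}L^{O(1)}$ with error $2^{-L}$.
\end{proposition}

\paragraph{Organization}
Section~\ref{sec:prelim} gives the rules for composing approximations, and Section~\ref{sec:stable} gives the partition into cells. Section~\ref{sec:small} treats small means. Section~\ref{sec:clusters} finds clusters, and Section~\ref{sec:round} uses them to build one round. Section~\ref{sec:final} completes the proofs.

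\section{Preliminaries}\label{sec:prelim}

\subsection{Notation and Useful Facts}

We write $\log$ for the base-two logarithm and assume that $n$ is large. All universes have size between $2$ and $n^{O(1)}$. We write $X_i=\1\{i\in X\}$, $p_i=\Pr[i\in X]$ and $P(T)=\Pr[T\subseteq X]$. If $P(T)>0$, we put $p^T_i=\Pr[i\in X\mid T\subseteq X]$. For a sequence $T$, these refer to its underlying set. For a vector $q$, we put $q(w)=\sum_{i\in w}q_i$.

From now on, $O^*$ hides factors $\log^{O(1)}n$, and $\tO$ hides factors $n^{o(1)}L^{O(1)}$. We take $L$ to be an integer with $\log n\le L\le\sqrt n$. For larger $L$, Theorem~\ref{thm:features} and Proposition~\ref{prop:bounded} hold by using all functions of $X$. We put $\delta=2^{-L}$ and call a quantity \emph{negligible} if it is at most $n^{O(1)}\delta$. Negligible error suffices in both statements, since we may add $O(\log n)$ to $L$.

\begin{fact}[\cite{KLS96,BCWZ99}]\label{fact:poly}
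For integers $R,\lambda\ge1$ there is a polynomial $q$ of degree at most $d=\min\{R,O(\sqrt{R\lambda})\}$ with $q(0)=1$ and $|q(j)|\le2^{-\lambda}$ for $j=1,\dots,R$.
\end{fact}
Interpolation at $0,\dots,d$ shows that $|q(j)|\le(d+1)u^d$ for all integers $0\le j\le u$.

\begin{fact}[\cite{BR94}]\label{fact:kwise}
Let $k\ge4$ be even, and let $Y$ be a sum of $k$-wise independent variables in $[0,1]$. Then $\Pr[|Y-\E Y|\ge A]\le8\big((k\E Y+k^2)/A^2\big)^{k/2}$.
\end{fact}

\begin{fact}[Quantum Search \cite{Gro96,BHMT02,DH96}]\label{fact:grover}
If $J\ge1$ of $P$ items are marked and $\sin^2\phi=J/P$, then $j$ Grover iterations output each marked item with probability $\sin^2((2j+1)\phi)/J$. A procedure with verifiable success of probability at least $\gamma$ can be amplified to success probability $1-\delta$ with $O(L/\sqrt\gamma)$ calls to it and its inverse. The minimum of $P$ numbers can be found with probability $1-\delta$ using $O(L\sqrt P)$ queries.
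\end{fact}

\subsection{Composing Approximations}

\paragraph{Protocols}
Alice holds $\omega\in\Omega$, Bob holds $w$, and both know $\Omega$ and the map $X$. Alice's messages may be random, with probabilities that can be computed within the time allowed by the cost. Bob's messages are arbitrary functions of $w$ and the transcript. For a transcript $\tau$, let $A_\tau(\omega)$ be the product of the probabilities of Alice's messages. The law of $\omega$ given $\tau$ is proportional to $\Pr[\omega]A_\tau(\omega)$. \emph{It does not depend on $w$}, so objects computed from it are known to both players and to the learner.

\begin{lemma}[Protocols]\label{lem:protocol}
Suppose a protocol uses $c$ bits, and each final transcript $\tau$ comes with a space $V_\tau$ of cost $c'$ and functions $F_{\tau,w}\in V_\tau$. Then $Z(w)$ is approximated at cost $O(c+c')$ with error $\max_w\E_{\omega,\tau}|F_{\tau,w}-Z(w)|$. Boundedness is preserved.
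\end{lemma}
\begin{proof}
Use the space $\sum_\tau A_\tau V_\tau$. Let $F_w=\sum_\tau A_\tau F_{\tau,w}$, summing over the transcripts consistent with $w$. Then $F_w(\omega)=\E[F_{\tau,w}(\omega)\mid\omega]$, and Jensen's inequality applies.
\end{proof}

Likewise, the cost of a product of approximations is at most the sum of their costs.

\paragraph{Query Algorithms}
Fix a list of $2^{\tO(1)}$ efficiently computable yes/no questions about $\omega$. Call a bit \emph{simple} if Bob can determine it by adaptively asking $\tO(1)$ of these questions. As functions of $\omega$, all simple bits lie in one space of cost $\tO(1)$.

\begin{lemma}[From Queries to Features]\label{lem:query}
Suppose a quantum algorithm makes $q_0$ queries to simple bits and $q_1$ queries to further bits $b_1,b_2,\dots$. Suppose each $b_j$ has a $[0,1]$-valued approximation $F_j$ in a common space of cost $c\ge1$. Then the acceptance probability has a bounded approximation of cost $\tO(q_0)+O(q_1c)$ with error $\sum_j\E|F_j-b_j|$.
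\end{lemma}
\begin{proof}
Each query raises the degree of the amplitudes by at most one in the string queried \cite{BBCMW01}. So the acceptance probability is a multilinear polynomial of degree at most $2q_0$ in the simple bits and $2q_1$ in the $b_j$. Substitute $F_j$ for $b_j$. The result lies in the span of the corresponding products of spanning functions. It equals the acceptance probability when the $b_j$ are replaced by independent bits with means $F_j$. These bits differ from the true ones with probability at most $\sum_j|F_j-b_j|$.
\end{proof}

\begin{lemma}[Searching Boxes]\label{lem:search}
Each of the following searches over $P$ boxes succeeds with probability $1-\delta$. Neither ever reports a false positive, even if its promise fails.
\begin{enumerate}
\item If at most $J$ boxes are occupied, we can detect a bad occupied box with $\tO(\sqrt P)$ occupancy queries and $\tO(\sqrt J)$ inspections. An inspection never rejects a good box, and rejects a bad one with probability at least $1/2$.
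\item If the boxes hold lists of total length at most $B\le n^{O(1)}$, we can detect a bad entry with $\tO(\sqrt{P+B})$ queries to lengths and entries.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), assume $1\le J\le P$ and let $2j+1$ be the largest odd integer not exceeding $\sqrt{P/J}$. After $j$ Grover iterations, each occupied box appears with probability $\Omega(1/J)$. Inspect the box if it is occupied, and amplify. For (2), apply (1) for each $h$ to the at most $B/2^h$ lists with length in $[2^h,2^{h+1})$, inspecting by Grover search.
\end{proof}

\section{Partitioning into Stable Cells}\label{sec:stable}

\begin{definition}[Stability]
A set $T$ is \emph{$c$-likely} if $|T|\le c$ and $P(T)\ge2^{-c}$. The random set $X$ is \emph{$(c,r)$-stable} if every $c$-likely $T$ satisfies $\sum_i(p^T_i-p_i)_+^2/p^T_i\le r$. We put $N(T)=\{i:p_i^T>2p_i\}$ if $T$ is $c$-likely, and $N(T)=\emptyset$ otherwise.
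\end{definition}

Subsets of likely sets are likely. For stable $X$, likely $T$ and $K\ge1$, the definition gives
\begin{equation}\label{eq:planted}
\sum_{i:\;p_i^T>(1+1/K)p_i}p_i^T\le4K^2r,\qquad\text{and in particular}\qquad p^T(N(T))\le4r.
\end{equation}

\begin{lemma}[Pinning]\label{lem:pin}
Suppose $|X|\le s$, and let $s,c,\lambda\ge1$ and $r>0$. Outside an exceptional event of probability at most $2^{-\lambda}$, we can partition $\Omega$ into $O(\lambda)\cdot2^{O((sc/r)\log u)}$ cells so that $X$ is $(c,r)$-stable conditioned on each cell. This takes time $u^{O(c)}$ times a polynomial in the input size.
\end{lemma}
\begin{proof}
Start with one cell. While some cell has a likely set $T$ violating stability, split it according to whether $T\subseteq X$. There are fewer than $|\Omega|$ splits.

The potential $\sum_iH(X_i\mid\text{cell})$, measured in nats, starts at no more than $s\ln(eu)$. Consider a split of a cell of probability $\pi$ in which $P(T)=q\ge2^{-c}$. The binary relative entropy of $a$ from $b\le a$ is at least $(a-b)^2/(2a)$. Hence the potential falls by at least $\pi qr/2$. The entropy of the partition rises by at most $\pi q\ln(e/q)\le\pi q(c+1)$. So the final partition has entropy $H\le2(c+1)s\ln(eu)/r$.

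By Markov's inequality, the cells of probability at least $e^{-2H}$ cover at least half of the mass. Keep these cells, and repeat on the rest $\lceil\lambda\rceil$ times.
\end{proof}

When we say that Alice \emph{pins} her set, she announces her cell. On the exceptional event the protocol stops with output $0$.

\begin{lemma}[Size of the Predicted Part]\label{lem:tail}
Let $X$ be $(c,r)$-stable and let $j\ge1$ be an integer with $j\log u\le c$. Then $\Pr[|X\cap N(T)|>16r+2]\le2^{-j}$ for every $T$.
\end{lemma}
\begin{proof}
Let $N=N(T)$. By \eqref{eq:planted}, $p(N)\le2r$, so every likely $T'$ satisfies $p^{T'}(N)\le2p(N)+4r\le8r$. We have $\E|X\cap N|^j=\sum_{T'\in N^j}P(T')$. Summing out one element at a time, the likely sequences contribute at most $(8r)^j$. The others contribute at most $u^j2^{-c}\le1$. So the moment is at most $(8r+1)^j$, and Markov's inequality finishes the proof.
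\end{proof}

\section{Approximation when the Mean Is Small}\label{sec:small}

Call $\alpha\in(0,1/2]$ \emph{admissible} if the following holds for all $s$ and $\lambda$ between $1$ and $n^{O(1)}$: whenever $|X|\le s$, the functions $Z(w)$ are approximated at cost $O^*(\lambda+\lambda^{1-\alpha}s^\alpha)$ with error $2^{-\lambda}$. By Fact~\ref{fact:poly}, applied to $|X\cap w|$, the value $1/2$ is admissible. We derive two lemmas from admissibility and then use them to improve $\alpha$.

\begin{lemma}[Inclusion--Exclusion outside the Predicted Part]\label{lem:ie}
Let $\alpha$ be admissible and let $t\ge1$ be an integer. There is $c=O^*(t)$, with $c\ge2t$, such that the following holds. If $X$ is $(c,r)$-stable, the functions $Z(w)$ with $p(w)\le t/11$ are approximated at cost $O^*(t+t^{1-\alpha}r^\alpha)$ with error $4\cdot2^{-t}$.
\end{lemma}
\begin{proof}
Put $j=t+\lceil t\log(u+1)\rceil$ and $c=j\lceil\log u\rceil$. We build a tree whose nodes are sequences $T$, each carrying a set $w_T\subseteq w$, starting with $w_\emptyset=w$. Write $A_T=w_T\cap N(T)$ and $B_T=w_T\setminus N(T)$. The children of $T$ are the sequences $(T,i)$ with $i\in B_T$, and
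\[
w_{(T,i)}=A_T\cup\{i'\in B_T:i'<i\}.
\]
Splitting according to the least element of $X\cap B_T$ gives $Z(w_T)=Z(A_T)-\sum_{i\in B_T}X_iZ(w_{(T,i)})$. Iterating,
\begin{equation}\label{eq:ie}
Z(w)=\sum_{|T|<t}(-1)^{|T|}\1\{T\subseteq X\}Z(A_T)+(-1)^t\sum_{|T|=t}\1\{T\subseteq X\}Z(w_T).
\end{equation}
The entries of a node are distinct. Different nodes of the same depth have different underlying sets: if $i<i'$ lie in $B_T$, then $i'$ occurs in every node of the subtree at $(T,i')$ and in no node of the subtree at $(T,i)$. A likely node satisfies $P(T)\le\prod_{i\in T}2p_i$, because each entry lies outside the set $N(\cdot)$ of the preceding prefix. The last sum in \eqref{eq:ie} therefore has expectation at most
\[
(2p(w))^t/t!+u^t2^{-c}\le2\cdot2^{-t}.
\]

In the first sum, $Z(A_T)$ indicates that $A_T$ is disjoint from the random set $X\cap N(T)$, which does not depend on $w$. Replace this random set by $\emptyset$ whenever it has more than $16r+2$ elements, and apply admissibility with $\lambda=j$. By Lemma~\ref{lem:tail}, the error is at most $2\cdot2^{-j}$ for each of at most $(u+1)^t$ sets $T$. If $V_T$ is the resulting space, then $\sum_{|T|<t}\1\{T\subseteq X\}V_T$ has the claimed cost and error.
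\end{proof}

\begin{lemma}[Thinning]\label{lem:thin}
Let $\alpha$ be admissible, let $1\le\lambda\le\mu$, and put $t_0=\sqrt{\lambda\mu}$. There is $c=O^*(t_0)$ such that the following holds. If $X$ is $(c,r)$-stable, the functions $Z(w)$ with $p(w)\le\mu$ are approximated at cost $O^*\big(t_0+t_0^{1-\alpha}(r\lambda/t_0)^\alpha\big)$ with error $2\cdot2^{-\lambda}$.
\end{lemma}
\begin{proof}
Let $t=\lceil Ct_0\log^2n\rceil$ for a large constant $C$, and take $c$ from Lemma~\ref{lem:ie}. Let $\rho$ be the largest power of two not exceeding $\min\{1,t/(11\mu)\}$, so that $\rho=O^*(\lambda/t_0)$. Let $H\subseteq[u]$ contain each element with probability $\rho$, $(c+1)$-wise independently and independently of $X$. Random polynomials over a field of characteristic two generate $H$ from $O^*(t)$ bits.

The random set $X\cap H$, on the product space, is $(c,\rho r+c)$-stable. Indeed, its likely sets $T$ are likely for $X$, the probabilities of elements outside $T$ are multiplied by $\rho$, and each element of $T$ contributes at most $1$. Apply Lemma~\ref{lem:ie} to $X\cap H$ and average the resulting functions over $H$. This approximates
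\[
\psi_w=\Pr_H[X\cap H\cap w=\emptyset]
\]
at the claimed cost with error $4\cdot2^{-t}$.

Let $R=64t/\rho=O(\mu+t)$. We have $\psi_w=1$ if $X\cap w=\emptyset$. If $|X\cap w|>R$, then Fact~\ref{fact:kwise} with $k=2t$ gives $\psi_w\le2^{-t}$. Take $q$ from Fact~\ref{fact:poly}, of degree $d=O(\sqrt{\lambda(\mu+t)})$. For large $C$ we have $4(d+1)u^d2^{-t}\le2^{-\lambda}$. Thus $q(|X\cap w|)\psi_w$ is within $2^{-\lambda}$ of $Z(w)$ everywhere. Replacing $\psi_w$ by its approximation adds at most $2^{-\lambda}$ to the error. The factor $q(|X\cap w|)$ has degree $d$ in the $X_i$ and adds $O^*(t_0)$ to the cost.
\end{proof}

\begin{proposition}[Small Sets]\label{prop:alpha}
Every $\alpha\in(\sqrt2-1,1/2]$ is admissible.
\end{proposition}
\begin{proof}
We show that if $\alpha$ is admissible, then so is $\alpha'=(1+\alpha)/(3+\alpha)$. The iterates starting from $1/2$ decrease to $\sqrt2-1$, so a constant number of steps suffices.

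For $s\le\lambda$, use polynomials of degree $s$. Otherwise let $b=\lceil\lambda^{1-\alpha'}s^{\alpha'}\rceil$, where we may take $s$ to be an integer. Alice pads her set to size $s$ with dummy elements and sends $b$ independent uniform elements of it. If one of them lies in $w$, Bob stops with output $0$, which is correct. Put $\mu=C(s/b)\lambda\log n$ for a large constant $C$. The probability that the protocol continues while $|X\cap w|\ge\mu/2$ is at most $e^{-b\mu/(2s)}\le2^{-\lambda}/(2u)$.

Alice now pins her set, with $c$ from Lemma~\ref{lem:thin} and $r=sc/b$. This takes $O^*(b)$ bits. At a transcript with $p(w)>\mu$, the event $|X\cap w|\ge\mu/2$ has conditional probability at least $1/(2u)$. Such transcripts therefore have total probability at most $2^{-\lambda}$, and we use the zero function there. At all others we apply Lemma~\ref{lem:thin}, with $t_0=O^*(\lambda\sqrt{s/b})$ and $r\lambda/t_0=O^*(\lambda s/b)$. By Lemma~\ref{lem:protocol}, the total cost is
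\[
O^*\big(b+\lambda(s/b)^{(1+\alpha)/2}\big)=O^*(b),
\]
since $(1-\alpha')(1+\alpha)/2=\alpha'$. The error is $O(2^{-\lambda})$, and increasing $\lambda$ by a constant completes the step.
\end{proof}

\section{Finding Clusters}\label{sec:clusters}

From here on the universe has size $u\le n$, except for the set-aside instance in Section~\ref{sec:final}. We fix the parameters
\[
\ell=\ln n,\quad G=e^{\ell^{0.6}},\quad k=2L,\quad K=k\lceil e^{\ell^{0.8}}\rceil,\quad\eta=e^{-\ell^{0.9}}/K,\quad c_0=\lceil5K\log n\rceil.
\]
The numbers $G,k,K,1/\eta,c_0$ are all $\tO(1)$, and $K\le n$. Call $X$ \emph{regular} if its size is a constant $a\ge1$ and it is $(c_0,\eta a/(4K^2))$-stable. Throughout this section $X$ is regular, and ``likely'' means $c_0$-likely.

Define smoothed marginals $\pi_i=a(p_i+n^{-2})/(a+un^{-2})$ and the probability distribution $\nu=\pi/a$. Then $p_i\le(1+1/n)\pi_i$, $\pi_i\ge n^{-3}$ and $\nu_i\ge n^{-4}$. For a sequence $T=(i_1,\dots,i_j)$, with repetitions allowed, put
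\[
f(T)=\frac{P(T)}{\pi_{i_1}\cdots\pi_{i_j}},\qquad
g(T)=\E\prod_{h=1}^j\Big(\frac{X_{i_h}}{\pi_{i_h}}-1\Big)=\sum_{S\subseteq[j]}(-1)^{j-|S|}f(T_S),
\]
where $T_S$ is the subsequence indexed by $S$. We first show that $g$ is tiny on typical sequences.

\begin{lemma}[Central Moments]\label{lem:moments}
$\E_{T\sim\nu^k}|g(T)|\le G^{-3k}$.
\end{lemma}
\begin{proof}
On sequences of length $K$, the function $f$ is the density, with respect to $\nu^K$, of $K$ independent uniform elements of $X$. Reveal these elements one at a time. After a prefix $T$, the next element equals $i$ with probability $p^T_i/a$, and it multiplies $f$ by $p_i^T/\pi_i$.

Call this step \emph{large} if $p_i^T>(1+1/K)p_i$. Some proper prefix is unlikely with probability at most $n^K2^{-c_0}\le G^{-4k}$. After a likely prefix, the step is large with probability at most $\eta$, by \eqref{eq:planted}. Let $b=\lceil4k\ell^{-0.3}\rceil\le5k\ell^{-0.3}$. Then, except with probability $G^{-4k}+(K\eta)^b\le2G^{-4k}$, there are fewer than $b$ large steps. Each of them multiplies $f$ by at most $n^3$, and all other steps together multiply it by at most $e^2$. Put $\Lambda=\exp(2+15k\ell^{0.7})$ and write $f=f_1+f_2$ with $f_1=f\1\{f\le\Lambda\}$. With norms taken under $\nu^K$, we have $\|f_1\|_2^2\le\Lambda$ and $\|f_2\|_1\le2G^{-4k}$.

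Now use the orthogonal (Hoeffding) decomposition of functions under $\nu^K$ into components indexed by $S\subseteq[K]$. We have $f(T)=\sum_Sg(T_S)$. Moreover, $g$ has mean zero in each argument, because $\sum_i\nu_iX_i/\pi_i=|X|/a=1$. So $g(T_S)$ is the $S$-component of $f$. By orthogonality, for some $S$ of size $k$ the $S$-component of $f_1$ has squared $L_2$ norm at most $\Lambda/\binom Kk\le\Lambda e^{-k\ell^{0.8}}$. The projection onto this component is a signed sum of $2^k$ conditional expectations, so the $S$-component of $f_2$ has $L_1$ norm at most $2^{k+1}G^{-4k}$. Hence $\E|g|\le\sqrt\Lambda\,e^{-k\ell^{0.8}/2}+2^{k+1}G^{-4k}\le G^{-3k}$.
\end{proof}

For a sequence $T$ of length $j\le k$, let $\bar g(T)=\E_{T'\sim\nu^{k-j}}|g(T,T')|$. For $j<k$, let
\[
E(T)=\{i:\bar g(T,i)>G^2\bar g(T)\}.
\]
These sets do not depend on $w$. Markov's inequality gives $\nu(E(T))\le G^{-2}$, and so
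\begin{equation}\label{eq:Esmall}
p(E(T))\le2a/G^2.
\end{equation}

\begin{lemma}[Structure of Avoidable Sets]\label{lem:structure}
Let $w\neq\emptyset$ satisfy $\Pr[X\cap w=\emptyset]\ge\delta$. Then for some sequence $T$ of length less than $k$, at least one of the following holds:
\[
\text{\textup{(a)}}\quad\pi(w\cap E(T))\ge\pi(w)/G;\qquad\qquad
\text{\textup{(b)}}\quad T\text{ is likely and }p^T(w\cap N(T))\ge\pi(w)/G.
\]
\end{lemma}
\begin{proof}
Suppose that both fail for every $T$. Let $\mu=\pi(w)$, and draw $T=(i_1,\dots,i_k)$ with independent entries from the distribution $\pi_i/\mu$ on $w$. Since $k$ is even,
\begin{equation}\label{eq:lower}
\E_Tg(T)=\E\big(|X\cap w|/\mu-1\big)^k\ge\delta.
\end{equation}
Call position $j$ \emph{special} if $i_j\in E(i_1,\dots,i_{j-1})$. Appending $i_j$ multiplies $\bar g$ by at most $G^2$ if $j$ is not special, and by at most $1/\nu_{i_j}\le n^4$ in any case. Let $b=\lceil k/\sqrt\ell\rceil$. If $T$ has fewer than $b$ special positions, Lemma~\ref{lem:moments} gives
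\[
|g(T)|\le G^{-3k}\,G^{2k}\,e^{4k\sqrt\ell}\le8^{-k}.
\]

For the other sequences we use $|g(T)|\le\sum_{S\subseteq[k]}f(T_S)$. The terms with $T_S$ unlikely sum to at most $2^k2^{-c_0}n^{3k}$. Fix $S$ and a set $J$ of $b$ positions. We claim that
\begin{equation}\label{eq:special}
\E_T\big[f(T_S)\,\1\{T_S\text{ is likely and all positions in }J\text{ are special}\}\big]\le4^kG^{-b}.
\end{equation}
Write $f(T_S)=\prod_{j\in S}p^{T_j}_{i_j}/\pi_{i_j}$, where $T_j=T_{S\cap[j-1]}$. Relax the condition that $T_S$ is likely to the condition that every $T_j$ is likely, and sum out $i_k,\dots,i_1$ in this order. The entry $i_j$ ranges over a set $A$, equal to $w\cap E(i_1,\dots,i_{j-1})$ if $j\in J$ and to $w$ otherwise. It contributes the factor $\pi(A)/\mu$ if $j\notin S$, and $p^{T_j}(A)/\mu$ if $j\in S$. Since (b) fails,
\[
p^{T_j}(A)\le2p(A)+\mu/G\le3\pi(A)+\mu/G.
\]
Since (a) fails, $\pi(A)\le\mu/G$ when $j\in J$. So every factor is at most $4$, and the factors with $j\in J$ are at most $4/G$. This proves \eqref{eq:special}.

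Summing over $S$ and $J$, we get $\E_Tg(T)\le8^{-k}+2^k2^{-c_0}n^{3k}+16^ke^{-k\ell^{0.1}}<\delta$. This contradicts \eqref{eq:lower}.
\end{proof}

\section{One Round of the Protocol}\label{sec:round}

Let $m=u^{1/\kappa}$. At a given transcript, a \emph{pair} $(Y,v)$ consists of a set $Y\subseteq X$ computed by Alice and a set $v\subseteq w$ chosen by Bob. A \emph{test} is a pair together with a bounded approximation of $\1\{Y\cap v=\emptyset\}$ of cost $\tO(m)$. All expectations and errors in the next lemma are averaged over the run of the protocol, for an arbitrary fixed $w$. The sets are taken to be empty if the protocol stops.

\begin{lemma}[One Round]\label{lem:round}
Let $4\le\kappa\le34/7$. If $\kappa>4$, assume Proposition~\ref{prop:bounded}. There is a protocol with $\tO(m)$ bits that either stops, or produces $\tO(1)$ tests $(Y_j,v_j)$, a set-aside pair $(Y,v)$, and a postponed set $X'\subseteq X$ computed by Alice. They satisfy:
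\begin{enumerate}
\item If the protocol does not stop, then $X\cap w=\bigcup_j(Y_j\cap v_j)\cup(Y\cap v)\cup(X'\cap w)$.
\item The errors of the tests are negligible, and so is the probability of stopping with $X\cap w=\emptyset$.
\item $\E|X'|\le\E|X|/2$.
\item $|Y|\le u/m^2$ and $\E|Y\cap v|=\tO(u/m^4)$.
\end{enumerate}
\end{lemma}

Alice begins by announcing $a=|X|$. We condition on this value and assume $a\ge1$.

\subsection{Clusters and Their Shapes}

Let $X^\circ\subseteq X$ be a random subset that is regular on some cell. In the next definition, all probabilities refer to $X^\circ$ on that cell. For each power of two $p\in[a/(Gu),1]$, define the \emph{class} $U_p=\{i:p/2<p_i\le p\}$.

\begin{definition}[Cluster]
A \emph{cluster} is a nonempty set $C=\{i\in U_p\cap N(T):\theta\le p_i^T<2\theta\}$, where $|T|<k$ and $\theta\le1$ is a power of two. Its \emph{shape} is $(s,\theta)$, where $s$ is the largest power of two not exceeding $\max\{1,\theta|C|/2\}$. We define the exponents $x$ and $y$ of the shape by
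\[
a/s=m^x,\qquad\theta=m^y\,a/u.
\]
\end{definition}

A cluster is named by $(T,p,\theta)$, which takes $\tO(1)$ bits. There are $O(\log^2n)$ shapes. From the definition and \eqref{eq:planted},
\begin{equation}\label{eq:cluster}
x\ge0,\qquad1\le\theta/p\le Gm^y,\qquad|C|\le4s/\theta=4m^{\kappa-x-y},\qquad\theta|C|\le\eta a,\qquad a\le u/m^y.
\end{equation}
The \emph{type} of a shape is given by the first row of the following table whose condition it meets.

\begin{center}
\begin{tabular}{lll}
\toprule
Type&Condition&Treatment\\
\midrule
weak&$y\le1$&postponed\\
A-list&$x\le2$ and $y\ge\kappa-3$&Lemma~\ref{lem:alice}\\
B-list&$s\le m^2$ and $y\le2$&Lemma~\ref{lem:blist}\\
sparse&$x>2$ and $y>2$&set aside\\
B-group&$2y-x\le6-\kappa$&Lemma~\ref{lem:group}\\
A-group&$2x-y\le6-\kappa$&Lemma~\ref{lem:group}\\
A-local&all remaining shapes&Lemma~\ref{lem:alice}\\
\bottomrule
\end{tabular}
\end{center}

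\begin{claim}\label{cl:shapes}
Shapes of the last three types satisfy $s>m^2$, $x<2$ and $1<y<\kappa-3$. In particular, there are none when $\kappa=4$.
\end{claim}
\begin{proof}
Such a shape has $y>1$. If $s\le m^2$, then $y>2\ge\kappa-3$ by the third row, and then $x>2$ by the second row. The shape would be sparse. So $s>m^2$. Since $a<u/m\le m^4$, this gives $x<2$, and the second row gives $y<\kappa-3$.
\end{proof}

\subsection{The Two Covers}\label{sec:covers}

\paragraph{Alice's Cover}
The following computation acts on the whole probability space and does not involve Bob.

\begin{algorithm}[h]
\caption{Extracting parts from $X$}
\begin{algorithmic}[1]
\State $X^\circ\gets X$.
\For{$j=1,2,\dots$}
\State Partition $\Omega$ by $|X^\circ|$. Where $|X^\circ|\ge1$, refine it into regular cells by Lemma~\ref{lem:pin} with $\lambda=L$.
\State Add to the exceptional event all cells of probability below $\delta/(\text{number of cells})$.
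\State If no remaining cell has a cluster of type A-list, A-group or A-local, \textbf{return} this partition.
\State Let $C_j$ be such a cluster, of shape $(s,\theta)$. At every $\omega\in\Omega$ with $|X^\circ\cap C_j|\ge s$, move the first $s$ elements of $X^\circ\cap C_j$ out of $X^\circ$ into the \emph{part} $X^{[j]}$. Elsewhere put $X^{[j]}=\emptyset$.
\EndFor
\end{algorithmic}
\end{algorithm}

Each partition has $2^{\tO(1)}$ cells. Given the cell and the event $T\subseteq X^\circ$ that define $C_j$, the mean of $|X^\circ\cap C_j|$ is at least $\theta|C_j|$. So $|X^\circ\cap C_j|\ge s$ with conditional probability at least $\theta/2$. Each iteration therefore lowers $\E|X^\circ|$ by at least $2^{-\tO(1)}$, and there are $2^{\tO(1)}$ iterations. The index $j$ serves as the name of the part $X^{[j]}$. For each shape, Alice has at most $m^x$ nonempty parts, which she keeps in $P=\lfloor m^x\rfloor$ slots.

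Alice announces her cell in the final partition, and the protocol stops if it is exceptional. If $X^\circ=\emptyset$ on the cell, Bob builds no cover.

\paragraph{Bob's Cover}
Here all probabilities refer to $X^\circ$ on the announced cell. If $\Pr[X^\circ\cap w=\emptyset]<\delta$, Bob stops the protocol. Otherwise, for each class $U_p$ he starts with $w'=w\cap U_p$ and applies Lemma~\ref{lem:structure} to $w'$ as long as it is nonempty. Note that $p/3\le\pi_i\le2p$ on $U_p$.

In case (a), he sends $T$ and deletes $E(T)$ from $w'$. This removes at least a $1/(6G)$ fraction of $w'$, so it happens $O(G\ell)$ times per class.

In case (b), one of the $O(\ell)$ values of $\theta$ gives a cluster $C\subseteq U_p$ with
\begin{equation}\label{eq:overlap}
\theta\,|w'\cap C|\ge p\,|w'|/G^2.
\end{equation}
By Alice's stopping rule, $C$ is not of an A-type. If $C$ is sparse, Bob adds $w'$ to the set $v$ and moves to the next class. Otherwise he deletes $C$ from $w'$. If $C$ is weak, he sends its name. If it is of type B-list or B-group, he adds it to a private list. By \eqref{eq:overlap}, the number of clusters that he deletes with given $p$ and $\theta$ is at most
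\begin{equation}\label{eq:count}
2G^2\ell\,\theta/p=\tO(m^y).
\end{equation}

\begin{claim}\label{cl:bob}
Bob's cover has the following properties.
\begin{enumerate}
\item Bob sends $\tO(m)$ bits. The expected number of elements of $X^\circ$ that lie in no class, or in a set that he sent, is $o(a)$.
\item If $v\ne\emptyset$, then $a<u/m^2$ and $\E|X^\circ\cap v|=\tO(u/m^4)$.
\item He lists $\tO(m^2)$ clusters of type B-list, and none unless $a<u/m$. For some $R=\tO(m^2)$ not depending on $w$, they satisfy $\sum_C\E|X^\circ\cap C|\le R$ and $\sum_C|C|a/u\le R$.
\end{enumerate}
\end{claim}
\begin{proof}
(1) The bound on bits follows from \eqref{eq:count} with $y\le1$. Elements in no class contribute at most $a/G$ to the expectation. The sets $E(T)$ contribute $O(\ell^2a/G)$, by \eqref{eq:Esmall}. A weak cluster contributes at most $p|C|\le\eta ap/\theta$, so by \eqref{eq:count} all of them contribute $O(G^2\ell^3\eta a)$.

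(2) A sparse shape has $a<u/m^2$ and $s<a/m^2$. By \eqref{eq:overlap}, $p|w'|\le G^2\theta|C|\le4G^2s<4G^2u/m^4$. Now sum over the classes.

(3) Use \eqref{eq:cluster} and \eqref{eq:count} with $1<y\le2$. Since $p|C|\le4sp/\theta$ and $s\le m^2$, we get $\sum_Cp|C|=\tO(m^2)$. Finally, $a/u\le Gp$.
\end{proof}

\subsection{Searching the Covers}

We now turn both covers into tests. We begin with the clusters that can be split into groups with small unions.

\begin{lemma}[Groups]\label{lem:group}
For each A-group shape, there is a test for the union of Alice's parts of that shape against $w$. For each B-group shape, there is a test for $X^\circ$ against the portion of $w$ covered by Bob's clusters of that shape. Both have negligible error and need no communication.
\end{lemma}
\begin{proof}
By Claim~\ref{cl:shapes} we have $\kappa>4$, so Proposition~\ref{prop:bounded} is available. Consider an A-group shape with $x\ge1$. Divide the slots into $\lceil m^{2x-2}\rceil$ groups of $O(m^{2-x})$ slots. The names in one group take $\tO(m^{2-x})$ bits. Given these names, the parts of the group lie in a known universe of size $O(m^{2+\kappa-2x-y})$, by \eqref{eq:cluster}. By Lemma~\ref{lem:protocol} and Proposition~\ref{prop:bounded}, the bit saying that the group avoids $w$ has a bounded approximation with error $\delta$ and cost
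\[
\tO\big(m^{2-x}+m^{(2+\kappa-2x-y)/4}\big).
\]
Grover search over the groups makes $\tO(m^{x-1})$ queries to these bits. By Lemma~\ref{lem:query}, the total cost is $\tO(m+m^{(\kappa-2+2x-y)/4})$. This is $\tO(m)$ because $2x-y\le6-\kappa$. If $x<1$, use a single group, whose universe has size $O(m^{\kappa-y})=O(m^4)$.

For a B-group shape, Bob has $\tO(m^y)$ clusters, with $1<y<2$. Apply the same calculation with $x$ and $y$ exchanged. The common space for the group bits is the sum of the spaces for all possible tuples of names.
\end{proof}

For Alice's other parts, sampling shows that $w$ has little contact with the clusters that contain them.

\begin{lemma}[Alice's Parts]\label{lem:alice}
Fix an A-list or A-local shape. There is a protocol with $\tO(m)$ bits that either finds an element of $X\cap w$ and stops, or does the following. It postpones some elements of the parts of this shape, in expectation at most a quarter of them. It gives a test, with negligible error, for their other elements against $w$.
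\end{lemma}
\begin{proof}
The players perform $\lceil m\rceil$ sampling steps. For every name $j$ of this shape they maintain an \emph{active set} $D_j$, initially $C_j$. Before each step, and after the last one, they permanently remove from $D_j$ every $i$ with
\[
\Pr\big[i\in X^{[j]}\;\big|\;\text{transcript so far},\ X^{[j]}\neq\emptyset\big]<\theta/16 .
\]
Conditioning on the transcript at the moment of removal shows that
\[
\Pr[i\in X^{[j]}\text{ and }i\text{ is removed from }D_j]\le(\theta/16)\Pr[X^{[j]}\neq\emptyset].
\]
Since $|C_j|\le4s/\theta$, at the end we have $\E|X^{[j]}\setminus D_j|\le\E|X^{[j]}|/4$. These are the postponed elements.

In each step Alice picks a uniformly random slot and announces the name $j$ in it, or that it is empty. Announcing $j$ conditions the current law exactly on the event $X^{[j]}\ne\emptyset$. The step then continues according to the type.
\begin{itemize}
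\item \emph{A-list.} Alice sends a uniform element of $X^{[j]}$, and Bob says whether it lies in $w$. Put $\gamma(j)=\theta|w\cap D_j|/(16s)$.
\item \emph{A-local.} Bob sends an element of $w\cap D_j$ if there is one, and Alice says whether it lies in $X^{[j]}$. Put $\gamma(j)=(\theta/16)\1\{w\cap D_j\ne\emptyset\}$.
\end{itemize}
In both cases $\gamma(j)\in[0,1]$, and given the transcript and $j$, the step finds a common element with probability at least $\gamma(j)$.

Let $\gamma_t$ be the value of $\gamma$ for the slot picked in step $t$, with value $0$ for an empty slot. Let $\bar\gamma_t$ be its average over Alice's $P$ slots at that time. Since $(1-\gamma)e^\gamma\le1$, the process $\1\{\text{nothing found}\}\exp(\sum_t\gamma_t)$ is a supermartingale with respect to the transcript. For fixed $\omega$, the process $\exp(\sum_t(\bar\gamma_t/2-\gamma_t))$ is also a supermartingale, since $e^{-\gamma}\le1-\gamma/2$. Apply Markov's inequality to both. Except with probability $2\delta$, either a common element is found or $\sum_t\bar\gamma_t\le4L$. The active sets only shrink, so in the latter case the final values satisfy
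\begin{equation}\label{eq:contact}
\sum_{j:\,X^{[j]}\ne\emptyset}\gamma(j)\le4LP/m.
\end{equation}

For an A-list shape, regard the slot holding $X^{[j]}$ as a box with the list $w\cap D_j$. An entry is bad if it lies in $X^{[j]}$. By \eqref{eq:contact}, the lists have total length at most $64La/(\theta m)=64Lm^{\kappa-1-y}\le64Lm^2$. Also $P\le m^2$, and all queries are simple. Lemmas~\ref{lem:search}(2) and~\ref{lem:query} give a test.

For an A-local shape, call the slot occupied if $w\cap D_j\neq\emptyset$. By Claim~\ref{cl:shapes}, $a>m^{x+2}$. So \eqref{eq:contact} bounds the number of occupied slots by $64LP/(\theta m)\le64Lm^{\kappa-3-y}$. To inspect a slot we query the bit $\1\{X^{[j]}\cap D_j\cap w=\emptyset\}$. Condition on the name $j$ and apply Proposition~\ref{prop:bounded} in the universe $C_j$. This gives the bit a bounded approximation with error $\delta$ and cost $\tO(m^{(\kappa-x-y)/4})$. Lemmas~\ref{lem:search}(1) and~\ref{lem:query} give total cost
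\[
\tO\big(m^{x/2}+m^{(3\kappa-6-x-3y)/4}\big).
\]
Both $2x-y$ and $2y-x$ exceed $6-\kappa$, and hence so do $x$ and $y$. Therefore $3\kappa-6-x-3y<7\kappa-30\le4$, and the cost is $\tO(m)$.
\end{proof}

It remains to search Bob's clusters of type B-list. The lists $X^\circ\cap C$ are short on average. They may still be long with noticeable probability, because one element can lie in many clusters. We remove the responsible elements during the search.

\begin{lemma}[Bob's List]\label{lem:blist}
There is a protocol with $\tO(m)$ bits that stops with probability at most $\delta$ and declares failure with probability at most $1/G$. Otherwise it gives a test, with negligible error, for $X^\circ$ against the portion $w_B$ of $w$ covered by Bob's B-list clusters.
\end{lemma}
\begin{proof}
By Claim~\ref{cl:bob}(3), we may assume $a<u/m$. Put $j=L+\lceil k\log(u+1)\rceil$. Alice pins $X^\circ$ with $c=j\lceil\log u\rceil$, $r=a/m$ and $\lambda=L$. From now on probabilities refer to the new cell. Let $d_i$ be the number of B-list clusters containing $i$. Bob declares failure if $\sum_id_ip_i>GR$. By Claim~\ref{cl:bob}(3) and Markov's inequality, this has probability at most $1/G$.

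Let $N'(T)=\{i\in N(T):p_i^T\ge a/u\}$. By \eqref{eq:planted}, $|N'(T)|\le4u/m$. For likely $T$,
\begin{equation}\label{eq:weighted}
\sum_{i\notin N'(T)}d_ip_i^T\le\sum_id_i(2p_i+a/u)\le3GR.
\end{equation}
Put $B=6GR$. The query algorithm starts with $T=\emptyset$ and repeats the following steps $k$ times.
\begin{enumerate}
\item Check whether $X^\circ\cap N'(T)$ meets $w_B$.
\item Search the lists $(X^\circ\cap C)\setminus N'(T)$ for an element of $w_B$, using Lemma~\ref{lem:search}(2) with the bound $B$.
\item Unless all these lists are empty, draw a uniform entry of their concatenation and add it to $T$.
\end{enumerate}
It accepts if it finds nothing. For step~3, draw an independent exponential variable for each list and find the list minimizing this variable divided by its length. This selects a list with probability proportional to its length. Steps~2 and~3 thus take $\tO(m)$ simple queries.

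Up to the errors of its subroutines, the algorithm is correct if the lists have total length at most $B$ in some repetition. The probability that $X^\circ$ contains an unlikely set of size at most $k$ is at most $(u+1)^k2^{-c}\le\delta$. The probability that this does not happen and all $k$ total lengths exceed $B$ is at most
\[
\sum_{(i_1,\dots,i_k)}P(i_1,\dots,i_k)\prod_{h=1}^k\frac{d_{i_h}}B\le2^{-k}.
\]
Here the sum is over likely sequences with $i_h\notin N'(i_1,\dots,i_{h-1})$ for all $h$, and we applied \eqref{eq:weighted} $k$ times.

We finally implement step~1. If $\kappa=4$, then $r<m^2$. By Lemma~\ref{lem:tail}, except with probability $\delta$, all sets $X^\circ\cap N'(T)$ with $|T|\le k$ have size $O(m^2)$. Grover search then takes $\tO(m)$ simple queries. If $\kappa>4$, treat the answer to step~1 as one queried bit for each $T$. The universe $N'(T)$ has size at most $4m^4$. So Proposition~\ref{prop:bounded} approximates this bit at cost $\tO(m)$ with error $2^{-j}$, and these errors sum to at most $\delta$. In both cases Lemma~\ref{lem:query} gives the test.
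\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:round}]
The players build the covers of Section~\ref{sec:covers}. They apply Lemma~\ref{lem:group} to every group shape, then Lemma~\ref{lem:blist}, and then Lemma~\ref{lem:alice} to every A-list and A-local shape. The set-aside pair is $(X^\circ,v)$ if $a<u/m^2$, and is empty otherwise. The set $X'$ consists of
\begin{itemize}
\item the elements postponed in Lemma~\ref{lem:alice};
\item the elements of $X^\circ$ that lie in no class or in a set sent by Bob;
\item all of $X^\circ$, if Lemma~\ref{lem:blist} declares failure.
\end{itemize}
Every element of a part is tested or postponed. Every element of $w$ that belongs to a class lies in a set that Bob sent, in a cluster that he listed, or in $v$. This gives property~1. The protocol stops only on exceptional events, on cells where disjointness has probability below $\delta$, or on finding a common element. Together with the three lemmas, this gives property~2. The three kinds of postponed elements contribute at most $a/4$, $o(a)$ and $a/G$ to $\E|X'|$, which gives property~3. Property~4 is Claim~\ref{cl:bob}(2).
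\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:final}

Run $L+\lceil\log u\rceil$ rounds of Lemma~\ref{lem:round}. Each round is applied to the set postponed by the previous one, under the law conditioned on the transcript so far. If a round stops, the output is $0$. By property~3, the last postponed set is empty except with probability $\delta$.

Place the set-aside pairs in disjoint copies of $[u]$ and let $(Y^*,v^*)$ be their union. By property~4,
\begin{equation}\label{eq:aside}
|Y^*|\le s^*=\tO(u/m^2),\qquad\E|Y^*\cap v^*|=\tO(u/m^4).
\end{equation}
Let $Z^*=\1\{Y^*\cap v^*=\emptyset\}$. Let $Z_j$ range over the indicators of all tests, and let $F_j$ be their approximations. When the last postponed set is empty, property~1 gives $Z(w)=Z^*\prod_jZ_j$. Since each $F_j$ takes values in $[0,1]$, every real-valued function $F^*$ then satisfies
\begin{equation}\label{eq:product}
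\Big|F^*\prod_jF_j-Z(w)\Big|\le|F^*-Z^*|+\sum_j|F_j-Z_j|.
\end{equation}
Otherwise the inequality holds with $1$ added on the right. By Lemma~\ref{lem:protocol}, it therefore suffices to approximate $Z^*$ at cost $\tO(m)$ with negligible error.

\begin{proof}[Proof of Proposition~\ref{prop:bounded}]
Take $\kappa=4$, for which Lemma~\ref{lem:round} is unconditional. By \eqref{eq:aside}, $|Y^*|=\tO(m^2)$. Grover search through $Y^*$ and Lemma~\ref{lem:query} give a bounded approximation of $Z^*$ of cost $\tO(m)=\tO(u^{1/4})$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:features}]
Let $u=n$. Choose a rational $\kappa$ with $\max\{4,1/\beta\}<\kappa<2+2\sqrt2$. Since $2+2\sqrt2<34/7$, Lemma~\ref{lem:round} applies. The expression
\[
(1-\alpha)(\kappa/2-2)+\alpha(\kappa-3)=(1+\alpha)\kappa/2-2-\alpha
\]
increases with $\kappa$, and equals $1$ at $\alpha=\sqrt2-1$ and $\kappa=2+2\sqrt2$. By Proposition~\ref{prop:alpha}, we can fix an admissible $\alpha$ for which it is at most $1$.

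Let $\mu=\tO(n/m^4)$ be at least $L$ and at least twice the bound on the expectation in \eqref{eq:aside}. After the rounds, Alice pins $Y^*$ with $\lambda=L$, with $c$ from Lemma~\ref{lem:thin}, and with $r=s^*c/m$. This takes $\tO(m)$ bits. Bob announces whether the conditional mean of $|Y^*\cap v^*|$ exceeds $\mu$, which happens with probability at most $1/2$. If it does, the players discard their tests and start again with the original set $X$, under the law conditioned on the transcript. After $L$ such attempts they output $0$, which adds at most $\delta$ to the error.

If the conditional mean is at most $\mu$, apply Lemma~\ref{lem:thin}. Here $t_0=\tO(m^{\kappa/2-2})$ and $rL/t_0=\tO(m^{\kappa-3})$. So $Z^*$ is approximated with error $2\delta$ at cost
\[
\tO\big(m^{\kappa/2-2}+m^{(1-\alpha)(\kappa/2-2)+\alpha(\kappa-3)}\big)=\tO(m).
\]
The total cost is $n^{1/\kappa+o(1)}L^{O(1)}\le n^\beta L^{O(1)}$.

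We check that the space can be computed in the required time. There are $2^{\tO(m)}$ transcripts. At each of them, the partitions, clusters, parts, active sets and sets $E(T)$ and $N(T)$ are obtained by enumerating tuples of length $\tO(m)$ and summing over the probability space. The recursion of Section~\ref{sec:small} has constant depth and enlarges that space by a factor $2^{\tO(m)}$. Bob's choices and the quantum algorithms determine only the coefficients of $F_w$, which we do not need to compute.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $M=1$ in the agnostic case, and let $\eps'=\eps/200$. Run Algorithm~\ref{alg:learn} on the universe of $2n$ literals with $L=\lceil\log(2nM/\eps')\rceil$. Use Theorem~\ref{thm:features} with an exponent slightly below $\beta$, so as to absorb powers of $\log n$. Let $D$ be the resulting bound on $\dim V$, and take $S=(D/\eps')^{C}$ for a large constant $C$. The time and sample size are as claimed.

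We first bound the training error. Let $w_1,\dots,w_M$ be the terms of the target formula, or let $w_1$ be an optimal conjunction. The function $\sum_jZ(w_j)$ has expected loss $\opt$ on a random example. The loss is $1$-Lipschitz, and the labeled examples make up half of the $2S$ points. So replacing each $Z(w_j)$ by its approximation in $V$ raises the average training loss by at most $2M2^{-L}\le\eps'$. For $\tau$ uniform in $(0,1]$, the probability that $\1\{F\ge\tau\}$ errs on an example is at most the loss of $F$ on it. Hence the expected training error of the chosen classifier is at most $\opt+\eps'$.

Now let $z$ be a fresh example, and give it and the unlabeled examples their hidden labels. Condition on the multiset of all $2S$ examples. This fixes $V$, which is computed deterministically from the empirical distribution, and the training half is a uniformly random subset. Thresholds of functions in $V$ have VC dimension at most $D+1$, so they induce $S^{O(D)}$ labelings. Apply Hoeffding's inequality for sampling without replacement and a union bound. The expected difference between the errors on the two halves is $O(\sqrt{D\log S/S})\le\eps'$. The classifier depends symmetrically on the $S$ points of the second half. So its error probability at $z$ equals its expected error on that half, which is at most $\opt+2\eps'$.

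If $\opt=0$, Markov's inequality gives error at most $\eps$ with probability at least $0.99$. In the agnostic case, it gives error at most $\opt+\eps/2$ with probability $\Omega(\eps)$. We then repeat the construction $O(1/\eps)$ times and select the best hypothesis on $\mathrm{poly}(1/\eps)$ fresh examples.
\end{proof}

\end{document}
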